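\documentclass[11pt,letterpaper,reqno]{amsart}
\usepackage[letterpaper,textwidth=6.45in,textheight=9in,centering]{geometry}
\usepackage{amssymb}
\usepackage[hidelinks]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\F}{\mathbb F}
\newcommand{\E}{\mathbb E}
\newcommand{\eps}{\varepsilon}

\title[Even sets and cocycles in high dimension]{Even sets and the maximum density\protect\\ of a simplicial cocycle in high dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\begin{abstract}
Given a red--blue colouring of the $(r-1)$-subsets of an $n$-element set, an $r$-set is even when it contains an even number of red sets. Mackey showed that for $r=4$ the least possible density of even sets tends to $5/16$. We determine the corresponding minimum asymptotically for large even $r$. It is $(1+o(1))/r$, uniformly in $n>r$, with relative error $O(\log\log\log r/\log\log r)$. Equivalently, the maximum density of a simplicial $(r-1)$-cocycle over the field of two elements is $1-(1+o(1))/r$. Kalai conjectured that the minimum number of even sets equals the Tur\'an number $T(n,r+1,r)$, and it follows that their ratio tends to one. The construction selects sets in stages ordered by a random flag of subspaces, and a cup product removes the remaining parity errors. The proof uses no computation.
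\end{abstract}
\maketitle

\section{Introduction}\label{sec:intro}

Fix an even integer $r\ge2$, and let every $(r-1)$-subset of a finite set $V$ be red or blue. An $r$-subset is \emph{even} or \emph{odd} according to the number of red sets inside it. A red set lies in none or in two of the $r$-subsets of a given $(r+1)$-set. Every $(r+1)$-set therefore has an even number of odd $r$-subsets, and so an odd number of even ones. It follows that the even sets have density at least $1/(r+1)$. How close to this counting bound can a colouring come?

For $n>r$ let $TC_r(n)$ be the least number of even $r$-sets in a colouring on $n$ vertices, and put $\mu_r(n)=TC_r(n)/\binom nr$. Averaging over subsets shows that $\mu_r(n)$ is nondecreasing in $n$. Denote its limit by $\tau_r$. It is elementary that $\tau_2=1/2$, and Mackey~\cite{Mackey} proved that $\tau_4=5/16$. In these two cases the counting bound is missed by factors of $3/2$ and $25/16$. We prove that the factor tends to one. Throughout, put
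\[
 \eps(r)=\frac{\log\log\log r}{\log\log r}.
\]

\begin{theorem}\label{thm:main}
There is an absolute constant $C$ such that, for all sufficiently large even $r$ and every $n>r$,
\[
 \frac1{r+1}\ \le\ \mu_r(n)\ \le\ \frac{1+C\eps(r)}{r+1}.
\]
In particular $r\tau_r\to1$ as $r\to\infty$ through the even integers.
\end{theorem}

This also describes a minimizing colouring on a typical $(r+1)$-set. The number of even sets inside a uniform $(r+1)$-set is odd and has mean $(r+1)\mu_r(n)$, which gives the following.

\begin{corollary}\label{cor:law}
For $r$ and $n$ as above, in every colouring that attains $TC_r(n)$, all but a fraction $C\eps(r)/2$ of the $(r+1)$-sets contain exactly one even $r$-set.
\end{corollary}

\subsection{Cocycles and Tur\'an systems}
We write $X-x$ and $X+x$ for deletion and insertion of a point. The coboundary of $g\colon\binom Vk\to\F_2$ is the function
\[
 \delta g(X)=\sum_{x\in X}g(X-x)\qquad\bigl(X\in\tbinom V{k+1}\bigr).
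\]
We have $\delta\delta=0$, and $g$ is a \emph{$(k-1)$-cocycle} if $\delta g=0$. Call $\varphi\colon\binom Vr\to\F_2$ an \emph{odd system} if $\delta\varphi$ is identically $1$. For even $r$, the odd systems are precisely the indicators of the even sets of colourings. One direction was observed above. For the other, $1+\varphi$ is a cocycle. Fix a vertex $v$, and put $\chi(S)=1+\varphi(S+v)$ if $v\notin S$ and $\chi(S)=0$ otherwise. Then $\delta\chi=1+\varphi$. Hence the largest support of an $(r-1)$-cocycle on $n$ vertices has size
\[
 f(n,r)=\binom nr-TC_r(n),
\]
and Theorem~\ref{thm:main} says that its density is $1-(1+o(1))/r$. For odd $r$ the question is trivial, because the constant function $1$ is a cocycle.

The Tur\'an number $T(n,r+1,r)$ is the least size of a family of $r$-sets with a member inside every $(r+1)$-set. An odd system is such a family, so
\[
 \frac1{r+1}\binom nr\le T(n,r+1,r)\le TC_r(n).
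\]
In this notation, a conjecture of Kalai~\cite[Conjecture~7.1]{Kalai} states that the second inequality is an equality for every even $r$. Theorem~\ref{thm:main} confirms this to first order.

\begin{corollary}\label{cor:kalai}
For all sufficiently large even $r$ and every $n>r$,
\[
 TC_r(n)\le(1+C\eps(r))\,T(n,r+1,r).
\]
\end{corollary}

The case $r=4$ is by now well understood. Mackey's theorem, which rests on a flag algebra certificate, gives $\mu_4(n)=5/16-\Theta(1/n)$. Wang obtained the same limit for Tur\'an systems (see~\cite[Sec.~1]{Huang}). Huang~\cite{Huang} then proved Kalai's equality for $r=4$ and all large $n$, classified the extremal families, and showed that $\mu_4(n)=5/16-3/(4n)+o(1/n)$. Much less was known in higher dimensions. The matrix construction of de Caen, Kreher and Wiseman~\cite{dCKW} gives $\tau_r\le1/4+2^{-r}$, and we know of no published upper bound on $\tau_r$ that tends to zero.

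Without the parity condition, let $t(r+1,r)$ be the limit of $T(n,r+1,r)/\binom nr$. De Caen's bound~\cite{deCaen} is $t(r+1,r)\ge1/r$. Frankl and R\"odl~\cite{FranklRodl} proved $t(r+1,r)\le(\log r+O(1))/r$. Pikhurko~\cite{Pikhurko} removed the logarithm, obtaining $4.911/(r+1)$ for large $r$, and Gao, Kuang, Pikhurko and Wang~\cite{GKPW} improved his bound. Pikhurko asked whether $t(r+1,r)=(1+o(1))/r$. Theorem~\ref{thm:main} shows that for even $r$ this density is attained even under the parity condition.

\subsection{Outline of the proof}
Section~\ref{sec:completion} reduces the theorem to finding a family of $k$-sets, of density close to $1/(k+1)$, with an odd number of members in almost every $(k+1)$-set. The reduction is a version modulo two of the recursion on initial segments in~\cite{Pikhurko}.

The family is selected in stages, in the spirit of R\"odl's nibble~\cite{Rodl}. Adding a $k$-set $R$ reverses the parity of every extension $R+x$, so we wish to add it only if nearly all its extensions are still wrong. The difficulty is that $R$ has unboundedly many extensions. We divide the vertices into a few blocks and arrange that the earlier decisions inside $R+x$ depend on $x$ only through its block. Then $R$ has just one test to pass for each block.

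Section~\ref{sec:height} defines the stage of a set from the sizes of its intersections with the blocks, using random vectors over a finite field. Such intersection sizes underlie the construction in~\cite{FranklRodl}, and vector labels were used for a different Tur\'an problem by Ellis, Ivan and Leader~\cite{EIL}. Section~\ref{sec:rule} gives the selection rule. Section~\ref{sec:tree} shows that the tests are almost independent, by a comparison with a branching process of the kind used by Spencer~\cite{Spencer}. Section~\ref{sec:density} completes the estimates.

\section{Completing an approximate system}\label{sec:completion}

The following proposition is proved in Sections~\ref{sec:height}--\ref{sec:density}.

\begin{proposition}\label{prop:approx}
There is an absolute constant $C_0$ with the following property. For every sufficiently large $k$ and every $n>k$, there is a random function $g\colon\binom{[n]}k\to\F_2$ such that
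\[
 \Pr[g(R)=1]\le\frac{1+C_0\eps(k)}{k+1},\qquad
 \Pr[\delta g(X)=0]\le C_0\eps(k)^2
\]
for every $k$-set $R$ and every $(k+1)$-set $X$.
\end{proposition}

The errors of $g$ can be corrected exactly at the price of a larger uniformity. The calculation is the Leibniz rule for cup products.

\begin{lemma}\label{lem:completion}
Let $k,\ell\ge2$ be even and let $n>k+\ell$. Suppose that a random function $g\colon\binom{[n]}k\to\F_2$ satisfies $\Pr[g(R)=1]\le\rho$ for every $k$-set $R$ and $\Pr[\delta g(X)=0]\le\eta$ for every $(k+1)$-set $X$. Then $\mu_{k+\ell}(n)\le\rho+\eta\tau_\ell$.
\end{lemma}

\begin{proof}
Put $r=k+\ell$ and $u=1+\delta g$. Since $k+2$ is even, $\delta u=0$. Let $\psi$ be a smallest odd system of $\ell$-subsets of $[n]$, relabelled by a uniform permutation independent of $g$. For $x_1<\dots<x_r$ define
\[
 \varphi(x_1,\dots,x_r)=g(x_1,\dots,x_k)+u(x_1,\dots,x_{k+1})\,\psi(x_{k+1},\dots,x_r).
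\]
Each value of $\varphi$ equals $1$ with probability at most $\rho+\eta\tau_\ell$. It suffices to show that $\varphi$ is always an odd system.

Let $X=\{x_1<\dots<x_{r+1}\}$, and put
\[
 Y=\{x_1,\dots,x_{k+1}\},\qquad Z=\{x_{k+1},\dots,x_{r+1}\}.
\]
Sum the first term of $\varphi$ over the sets $X-x_i$. The indices $i\le k+1$ contribute $\delta g(Y)$. The other $\ell$ indices contribute equal terms, which cancel. For the second term, the indices $i\le k+1$ contribute
\[
 \bigl(\delta u(Y+x_{k+2})+u(Y)\bigr)\,\psi(Z-x_{k+1})=u(Y)\,\psi(Z-x_{k+1}),
\]
and each $i\ge k+2$ contributes $u(Y)\psi(Z-x_i)$. The total is $u(Y)\,\delta\psi(Z)=u(Y)$. Thus $\delta\varphi(X)=\delta g(Y)+u(Y)=1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The lower bound is the counting bound. For large even $k$ and any even $\ell\ge2$, the proposition and the lemma give
\begin{equation}\label{eq:recursion}
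 \tau_{k+\ell}\le\frac{1+C_0\eps(k)}{k+1}+C_0\eps(k)^2\,\tau_\ell .
\end{equation}
First write $r=k+\ell$ with $k,\ell\ge r/3$ both even. If $r$ exceeds a suitable constant $r_0$, then~\eqref{eq:recursion} gives $r\tau_r\le6+\frac12\ell\tau_\ell$. By induction, $r\tau_r\le\max(12,r_0)$ for all even $r$.

Now apply~\eqref{eq:recursion} with $\ell=2\lceil\eps(r)r\rceil$ and $k=r-\ell$. Then $\eps(k)=O(\eps(r))$, so the first term is $(1+O(\eps(r)))/(r+1)$. The second is $O(\eps(r)^2/\ell)=O(\eps(r)/r)$. Since $\mu_r(n)\le\tau_r$, the theorem follows.
\end{proof}

\section{The height of a profile}\label{sec:height}

From now on $k$ is sufficiently large, and all implied constants are absolute. Let
\[
 L=\Bigl\lfloor\frac{\log\log k}{5\log\log\log k}\Bigr\rfloor,
\]
let $q$ be the power of two with $L^2\le q<2L^2$, and put $m=q^{L+4}$. There will be $L$ stages and $m$ blocks. We have $1/L=O(\eps(k))$ and $\log m\le(2/5+o(1))\log\log k$, so
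\begin{equation}\label{eq:size}
 L^2m\le\sqrt{\log k}.
\end{equation}

We work on the union $\Omega$ of the infinite \emph{blocks} $\Omega_j=\{j\}\times\mathbb N$, for $j\in[m]$. The \emph{profile} of a finite set $X\subset\Omega$ is the vector $(|X\cap\Omega_j|)_{j\in[m]}$. The size of a profile is the sum of its entries, and $e_j$ denotes the $j$th unit vector.

Choose independent uniform vectors $u_1,\dots,u_{L+1}$ and $v_{j,i}$ ($j\in[m]$, $i\ge1$) in $\F_q^{k+1}$. The \emph{vectors of} a profile $a$ are the $v_{j,i}$ with $i\le a_j$. Write $W(a)$ for their span, and define the \emph{height}
\[
 h(a)=\max\{t\in\{0,\dots,L+1\}: u_1,\dots,u_t\in W(a)\}.
\]
It is nondecreasing in each entry of $a$. A profile $\theta$ of size $k+1$ is a \emph{basis} if its vectors are linearly independent. If $\theta$ is a basis and $a,a'\le\theta$, then the entrywise minimum $a\wedge a'$ satisfies $W(a\wedge a')=W(a)\cap W(a')$. Therefore
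\begin{equation}\label{eq:min}
 h(a\wedge a')=\min\{h(a),h(a')\}.
\end{equation}

\subsection{Stages and directions}
For a basis $\theta$ and $1\le t\le L$ put
\[
 J_t(\theta)=\{j:\ \theta_j\ge2,\ h(\theta-e_j)=t,\ h(\theta-2e_j)=0\}.
\]
If $\theta$ has size $k+1$ and is not a basis, put $J_t(\theta)=\varnothing$. In a $(k+1)$-set $X$ with profile $\theta$, a point has \emph{stage} $t$ if the index of its block is in $J_t(\theta)$. The remaining points have no stage. The number of points of stage $t$ is
\[
 n_t(\theta)=\sum_{j\in J_t(\theta)}\theta_j .
\]

For a profile $p$ of size $k$ with $1\le h(p)\le L$, put
\[
 B(p)=\{j:\ p_j\ge1,\ h(p-e_j)=0\},\qquad
 D(p)=\{j\in B(p):\ p+e_j\text{ is a basis}\}.
\]
Call such a profile \emph{active} if $D(p)\ne\varnothing$. The members of $D(p)$ are its \emph{directions}. Comparing the definitions gives
\begin{equation}\label{eq:direction}
 j\in D(p)\quad\Longleftrightarrow\quad j\in J_{h(p)}(p+e_j).
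\end{equation}
In particular, deleting a point of stage $t$ leaves a set whose profile is active of height $t$, and the block of the deleted point is one of its directions. The next lemma shows that all directions agree about the earlier stages.

\begin{lemma}\label{lem:exchange}
Let $p$ be active of height $t$, let $j\in D(p)$, and put $\theta=p+e_j$.
\begin{enumerate}
\item[(a)] If $i\ne j$ and $p_i\ge1$, then $h(p-e_i)=\min\{t,h(\theta-e_i)\}$.
\item[(b)] For $1\le s<t$ the set $J_s(\theta)$ does not depend on $j$, and it is disjoint from $B(p)$.
\end{enumerate}
\end{lemma}

\begin{proof}
If $i\ne j$ and $1\le c\le p_i$, then $p\wedge(\theta-ce_i)=p-ce_i$. By~\eqref{eq:min},
\[
 h(p-ce_i)=\min\{t,h(\theta-ce_i)\}.
\]
The case $c=1$ is (a). For (b) it is enough to prove that
\[
 J_s(\theta)=\{i:\ p_i\ge2,\ h(p-e_i)=s,\ h(p-2e_i)=0\}.
\]
The cases $c=1,2$ show that the two sides agree outside $j$. The index $j$ belongs to neither side, since $h(\theta-e_j)=t$ and $h(p-e_j)=0$.
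\end{proof}

\subsection{Typical profiles}
Put $\alpha_t=q^{-t}(1-1/q)^2$, so that $\alpha_t\ge q^{-L}/2$ for $t\le L$. A basis $\theta$ is \emph{typical} if
\begin{enumerate}
\item[(T1)] $\theta_j=(1\pm1/q)(k+1)/m$ for every $j$;
\item[(T2)] $|J_t(\theta)|=(1\pm1/q)\alpha_tm$ for $1\le t\le L$;
\item[(T3)] $|D(\theta-e_i)|\ge(1-4/q)m$ for every $i\in J_1(\theta)\cup\dots\cup J_L(\theta)$.
\end{enumerate}

\begin{lemma}\label{lem:typical}
Place $k+1$ points in uniform blocks, independently of one another and of the vectors, and let $\theta$ be their profile. The probability that $\theta$ is not a basis is at most $2/q$. The probability that it is a basis but is not typical is at most $\exp(-q)$.
\end{lemma}

\begin{proof}
The first probability is at most $\sum_{i\ge1}q^{-i}\le2/q$. For the second we use Chernoff's inequality: for $0<\gamma\le1$, a binomial variable with mean $\nu$ differs from $\nu$ by more than $\gamma\nu$ with probability at most $2\exp(-\gamma^2\nu/3)$. Thus (T1) fails with probability at most $2m\exp(-k/(3mq^2))$.

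Condition on a profile $\theta$ satisfying (T1), and on its vectors, assuming that they form a basis. The coordinates of $u_1,\dots,u_{L+1}$ in this basis are independent and uniform. We have $j\in J_t(\theta)$ exactly when the coordinate at $v_{j,\theta_j}$ vanishes in $u_1,\dots,u_t$ but not in $u_{t+1}$, and the coordinate of $u_1$ at $v_{j,\theta_j-1}$ is nonzero. Hence $|J_t(\theta)|$ is binomial with mean $\alpha_tm\ge q^4/2$. So (T2) fails with probability at most $2L\exp(-q^2/6)$.

For $i$ as in (T3) we have $i\in D(\theta-e_i)$. An index $j\ne i$ belongs to $D(\theta-e_i)$ provided that
\[
 h(\theta-e_j)=0\qquad\text{and}\qquad v_{j,\theta_j+1}\notin W(\theta-e_i).
\]
The first condition fails with probability $1/q$, independently over $j$. For each fixed $i\in[m]$ the same is true of the second, since $W(\theta-e_i)$ is a hyperplane and the vectors $v_{j,\theta_j+1}$ have not been exposed. With probability at least $1-2(m+1)\exp(-m/(3q))$, each of these $m+1$ conditions fails for at most $2m/q$ indices $j$, and then (T3) holds. The three failure probabilities sum to less than $\exp(-q)$ for large $k$.
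\end{proof}

\section{The selection rule}\label{sec:rule}

In this section and the next the vectors are fixed and arbitrary.

\subsection{The rates}
We aim to leave a fraction
\[
 b_t=\Bigl(\frac{L+3-t}{L+3}\Bigr)^2\qquad(0\le t\le L)
\]
of the $(k+1)$-sets with the wrong parity after stage $t$. For $1\le t\le L$ put $\gamma_t=1-b_t/b_{t-1}$, and define $\lambda_t>0$ by
\begin{equation}\label{eq:lambda}
 \frac{1+\exp(-2\lambda_t)}2=1-\gamma_t .
\end{equation}
We have $\gamma_t\le7/16$, so $\lambda_t<3/2$ and $\lambda_t=\gamma_t+O(\gamma_t^2)$. Also $\gamma_t\le2/(L+4-t)$, which gives $b_{t-1}\gamma_t^2\le4/(L+3)^2$. Since $b_{t-1}\gamma_t=b_{t-1}-b_t$, it follows that
\begin{equation}\label{eq:total}
 \sum_{t=1}^L b_{t-1}\lambda_t\le1+O(1/L).
\end{equation}

For a profile $\theta$ of size $k+1$ define
\[
 w_t=\frac{\lambda_t}{\alpha_t(k+1)},\qquad
 \beta_t(\theta)=\prod_{s=1}^t\frac{1+(1-2w_s)^{n_s(\theta)}}2,
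\]
with $\beta_0(\theta)=1$. Note that $w_t\le m/(k+1)<1/2$, and so $2^{-L}\le\beta_t(\theta)\le1$.

Let $p$ be active of height $t$. By Lemma~\ref{lem:exchange}(b), the numbers $n_s(p+e_j)$ with $s<t$ are the same for every $j\in D(p)$. We may therefore define
\begin{equation}\label{eq:pi}
 \pi(p)=w_t\,\beta_{t-1}(p+e_j)^{1-|D(p)|}\qquad(j\in D(p)).
\end{equation}
Put $\Lambda=m2^{Lm}$. By~\eqref{eq:size},
\begin{equation}\label{eq:Lambda}
 \pi(p)\le\frac{\Lambda}{k+1}<1,\qquad (m\Lambda)^L=k^{o(1)} .
\end{equation}

\subsection{The selected sets}
The \emph{key} of a $k$-set $R$ with active profile $p$ is the pair
\[
 \Bigl(p,\ R\cap\bigcup_{j\in B(p)}\Omega_j\Bigr).
\]
For each possible key toss an independent coin, which succeeds with probability $\pi(p)$. Sets with the same key share their coin.

We define the selected $k$-sets, and counts $N_t(X)$ for all $(k+1)$-sets $X$, by induction on $t$. Put $N_0(X)=0$. A $k$-set $R$ whose profile $p$ is active of height $t$ is \emph{selected} if its coin succeeds and
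\begin{equation}\label{eq:test}
 N_{t-1}(R+x)\text{ is even}\qquad\text{for all }j\in D(p)\text{ and }x\in\Omega_j\setminus R .
\end{equation}
Then let $N_t(X)$ be the number of points $x\in X$ which have a stage at most $t$ and for which $X-x$ is selected. Sets with inactive profiles are never selected.

\begin{lemma}\label{lem:blind}
Let $R$ have an active profile $p$ of height $t$, and let $j\in D(p)$. For every outcome of the coins, $N_{t-1}(R+x)$ is the same for all $x\in\Omega_j\setminus R$.
\end{lemma}

\begin{proof}
We prove two assertions by induction. In both, $i$ ranges over the indices at which the profile is positive.
\begin{enumerate}
\item[$(\mathrm A_t)$] If $X,X'$ have the same profile $\theta$ of size $k+1$ and agree on each block $\Omega_i$ with $h(\theta-e_i)\le t$, then $N_t(X)=N_t(X')$.
\item[$(\mathrm B_t)$] If $R,R'$ have the same active profile $p$ of height $t$ and agree on each block $\Omega_i$ with $h(p-e_i)<t$, then both or neither are selected.
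\end{enumerate}
Assertion $(\mathrm A_0)$ is trivial. Assume $(\mathrm A_{t-1})$ and take $R,R'$ as in $(\mathrm B_t)$. They have the same key. Let $j\in D(p)$, $x\in\Omega_j\setminus R$ and $x'\in\Omega_j\setminus R'$, and put $\theta=p+e_j$. If $h(\theta-e_i)\le t-1$, then $i\ne j$ and $h(p-e_i)\le t-1$. Thus $R+x$ and $R'+x'$ agree on $\Omega_i$, and
\[
 N_{t-1}(R+x)=N_{t-1}(R'+x').
\]
This proves $(\mathrm B_t)$. The case $R'=R$ is the statement of the lemma.

Finally assume $(\mathrm B_s)$ for $1\le s\le t$, and take $X,X'$ as in $(\mathrm A_t)$. They have the same points of stage at most $t$. Let $x\in\Omega_j$ be one of these, of stage $s$, and put $p=\theta-e_j$. The sets $X-x$ and $X'-x$ agree on $\Omega_j$. If $i\ne j$ and $h(p-e_i)<s$, then $h(\theta-e_i)<s$ by Lemma~\ref{lem:exchange}(a), so they agree on $\Omega_i$ as well. By $(\mathrm B_s)$, both or neither are selected. This proves $(\mathrm A_t)$.
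\end{proof}

\section{The parity on a fixed set}\label{sec:tree}

By Lemma~\ref{lem:blind}, condition~\eqref{eq:test} consists of one test in each direction. The exponent in~\eqref{eq:pi} would compensate exactly for all but one of them if they were independent. We show that the error made by assuming this is negligible.

\begin{lemma}\label{lem:tree}
For every choice of the vectors and every $(k+1)$-set $X\subset\Omega$ with profile $\theta$,
\[
 \Pr[N_L(X)\text{ is even}]\le\beta_L(\theta)+k^{-1/4},\qquad
 \E N_L(X)\le\sum_{t=1}^L\beta_{t-1}(\theta)\,n_t(\theta)\,w_t+k^{-1/10}.
\]
\end{lemma}

\begin{proof}
\emph{A recursive evaluation.}
We compute $N_L(X)$ by a tree of calls, starting from the root call $(X,L)$. A \emph{call} $(Y,t)$ performs one \emph{trial} for each point $y\in Y$ of stage $s\le t$. The trial examines the coin of $Y-y$, and it succeeds if that coin does. Let $p$ be the profile of $Y-y$ and let $y\in\Omega_i$. A successful trial makes the calls
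\[
 (Y-y+x_j,\ s-1)\qquad(j\in D(p)\setminus\{i\}),
\]
where $x_j$ is the first point of $\Omega_j\setminus(X\cup Y)$. The point $y$ is \emph{ready} if its trial succeeds and all these calls return even numbers. The call $(Y,t)$ starts a counter at zero. For $s=1,\dots,t$ in turn, if the counter is even, it adds the number of ready points of stage $s$. It returns the final value.

The value returned is $N_t(Y)$, by induction on $t$. Indeed, by Lemma~\ref{lem:blind} the calls made by a trial settle~\eqref{eq:test} for $Y-y$ in the directions other than $i$. In direction $i$ the condition is that $N_{s-1}(Y)$ is even.

The passage from $Y$ to $Y-y+x_j$ changes only blocks indexed by $B(p)$. By Lemma~\ref{lem:exchange}(b), these two sets have the same points of each stage less than $s$. Consequently, in every call $(Y,t)$ the points of each stage $s\le t$ are the points of stage $s$ in $X$. In particular every trial takes place at a point of $X$, and the stages of the trials decrease strictly along every path away from the root.

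\smallskip\noindent\emph{Independent coins.}
In the \emph{ideal run} we follow the same procedure, but give each trial a fresh independent coin with the same success probability $\pi(p)$. We claim that a call $(Y,t)$ then returns an even number with probability $\beta_t(\theta)$. This is clear for $t=0$. By induction and~\eqref{eq:pi}, a point of stage $s\le t$ is ready with probability
\[
 \pi(p)\,\beta_{s-1}(\theta)^{|D(p)|-1}=w_s ,
\]
and these events are independent for the different trials of the call. The numbers of ready points at the various stages are therefore independent binomial variables with parameters $n_s(\theta)$ and $w_s$. The final counter is even exactly when all of them are even, which proves the claim. It also follows that the value returned by the root has mean $\sum_t\beta_{t-1}(\theta)n_t(\theta)w_t$.

Perform the trials in depth-first order. As long as no key is repeated, the true run also sees fresh coins. The two runs can thus be coupled so that they coincide whenever all trials of the ideal run have distinct keys.

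\smallskip\noindent\emph{Repeated keys.}
Let $\mathcal E$ be the event that, in the ideal run, two successful trials take place at the same point of $X$. We show that outside $\mathcal E$ a trial is determined by its key.

Consider a trial at $y\in\Omega_i$ in a call $(Y,t)$, and let $p$ be the profile of $Y-y$. The key determines the set
\[
 S=\bigl(X\setminus(Y-y)\bigr)\cap\bigcup_{l\in B(p)}\Omega_l .
\]
Every member of $S$ is the point of this trial or of one of its ancestors. We have $y\in S$, since $i\in B(p)$. For a trial of the root call, $S=\{y\}$.

Otherwise the call was made by a successful parent trial, at a point $y'\in\Omega_{i'}$ and with a profile $p'$. Then $Y$ has profile $p+e_i=p'+e_j$ for some $j\in D(p')\setminus\{i'\}$. As $h(p'-e_{i'})=0$, Lemma~\ref{lem:exchange}(a) gives $h(p+e_i-e_{i'})=0$. The points $y$ and $y'$ have different stages, so $i\ne i'$. Hence $p_{i'}=p'_{i'}\ge1$ and $h(p-e_{i'})=0$, that is, $i'\in B(p)$. Thus $y'\in S$.

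The key therefore determines $y$ as the member of $S$ of least stage. It shows whether the call is the root, and if not, it determines $y'$ as the member of second least stage. Outside $\mathcal E$ the point $y'$ identifies the parent trial. The equation $e_j=p+e_i-p'$ then identifies the call, and hence the trial.

\smallskip\noindent\emph{The error.}
Let $Q$ be the number of calls in the ideal run. By~\eqref{eq:Lambda}, the trials of a single call make at most $m\Lambda$ calls in expectation. The tree has depth at most $L$, so
\[
 \E Q\le\sum_{d=0}^L(m\Lambda)^d=k^{o(1)}.
\]
Fix $y\in X$ of stage $s$. The collection of trials at $y$ is determined by the coins of the trials of stage greater than $s$. Condition on these coins. If there are at most $k^{1/3}$ trials at $y$, then two of them succeed with probability at most $k^{2/3}\Lambda^2/(k+1)^2$. There are never more than $Q$ trials at one point. Summing over $y$ and using Markov's inequality gives
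\[
 \Pr[\mathcal E]\le\Pr[Q>k^{1/3}]+\Lambda^2k^{-1/3}\le k^{-1/3+o(1)}\le k^{-1/4}.
\]
This proves the first assertion.

For the second, let $Z$ be the number of successful trials of the root call in the true run. These trials have distinct keys, as their sets $S$ differ. So $Z$ is a sum of independent indicators with mean at most $\Lambda$, and $\E Z^2\le2\Lambda^2$. Since $N_L(X)\le Z$, the true mean exceeds the ideal mean by at most
\[
 \E[Z\mathbf 1_{\mathcal E}]\le\sqrt2\,\Lambda\,k^{-1/8}\le k^{-1/10},
\]
by the Cauchy--Schwarz inequality.
\end{proof}

\section{The density estimate}\label{sec:density}

The count $N_L(X)$ omits the selected sets $X-x$ for which $x$ has no stage. It remains to average over profiles and to account for these sets.

\begin{proof}[Proof of Proposition~\ref{prop:approx}]
Choose the vectors and then the coins. Independently, give each $x\in[n]$ a uniform index $c(x)\in[m]$, and identify $x$ with the point $(c(x),x)$ of $\Omega$. Put $g(R)=1$ if $R$ is selected and its profile $p$ satisfies $|D(p)|\ge(1-4/q)m$. Put $g(R)=0$ otherwise.

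Fix a $(k+1)$-set $X\subseteq[n]$ and let $\theta$ be its profile. If $\theta$ is typical, then (T1) and (T2) give $n_t(\theta)w_t=\lambda_t(1+O(1/q))$. As $w_t\le1/q$ and $\lambda_t<3/2$, it follows that
\[
 (1-2w_t)^{n_t(\theta)}=\exp(-2\lambda_t+O(1/q)).
\]
By~\eqref{eq:lambda} and $q\ge L^2$, we obtain $\beta_t(\theta)=b_t(1+O(1/L))$ for all $t$. Together with~\eqref{eq:total}, this gives
\[
 \beta_L(\theta)=O(L^{-2}),\qquad
 \sum_{t=1}^L\beta_{t-1}(\theta)n_t(\theta)w_t\le1+O(1/L).
\]
If $\theta$ is not a basis, the last sum is zero. For any $\theta$ it is at most $m$, because $w_t\le m/(k+1)$. Moreover $m\exp(-q)=O(1/L)$, since $\log m=O(L\log L)$. Lemmas~\ref{lem:typical} and~\ref{lem:tree} now show that, over all the random choices,
\begin{equation}\label{eq:averaged}
 \Pr[N_L(X)\text{ is even}]=O(L^{-2}),\qquad \E N_L(X)\le1+O(1/L).
\end{equation}

Let $N$ be the number of $x\in X$ with $g(X-x)=1$. Write $N=N'+N''$, where $N'$ counts those $x$ which have a stage. Then $N'\le N_L(X)$, and (T3) gives equality when $\theta$ is typical. For a fixed $x\in X$, the value $g(X-x)$ and the profile $p$ of $X-x$ are determined without exposing $c(x)$. If $g(X-x)=1$, then by~\eqref{eq:direction} the point $x$ has a stage exactly when $c(x)\in D(p)$. This has conditional probability at least $1-4/q$. Hence $\E N''\le(4/q)\E N$, and~\eqref{eq:averaged} gives
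\[
 \E N\le\frac{\E N_L(X)}{1-4/q}\le1+O(1/L),\qquad \E N''=O(L^{-2}).
\]
Since $\delta g(X)$ is the parity of $N$,
\[
 \Pr[\delta g(X)=0]\le\Pr[\theta\text{ is not a typical basis}]+\Pr[N_L(X)\text{ is even}]+\E N''=O(L^{-2}).
\]

These bounds hold for every $X$, so they persist if we finally relabel $[n]$ by an independent uniform permutation. After this relabelling, $\Pr[g(R)=1]$ is the same for all $R$, and it equals $\E N/(k+1)$. As $1/L=O(\eps(k))$, the proposition follows.
\end{proof}

\section{Further questions}\label{sec:questions}

Theorem~\ref{thm:main} and de Caen's bound give $0\le r\tau_r-1=O(\eps(r))$. We do not know the true order of this difference. Two exponentials separate $L$ from $k$ in our construction. The number of blocks is exponential in the number of stages, and the chance of passing the tests in~\eqref{eq:test} is exponentially small in the number of blocks. Is $r\tau_r-1$ bounded by a negative power of $r$?

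The argument is asymptotic in $r$. It does not recover the value of $\tau_4$, and it does not determine $\tau_r$ for any fixed $r\ge6$. It also leaves open the exact equality $TC_r(n)=T(n,r+1,r)$ conjectured by Kalai, even at the level of the limiting densities for a fixed $r\ge6$.

\end{document}
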